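\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbf R}}
\newcommand{\T}{{\mathbf T}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\e}{{\mathfrak e}}
\newcommand{\rr}{{\mathfrak r}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Dollard asymptotics for large solutions]
{Dollard asymptotics for large solutions of long--range Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper concerns the large time behaviour of solutions to
$$i\partial_t u+\tfrac12\Delta u=|u|^{p-1}u,\quad (t,x)\in\R\times\R^n,\qquad u(0)=f,$$
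in the long--range regime $1<p\le 1+2/n$, for arbitrary data of finite mass, energy and variance. In every dimension we prove that, if $p>1+1/n$, each solution is asymptotic in $H^1$ to a free wave corrected by Dollard's phase. The exponent $1+1/n$ is sharp: below it, the only solution with Dollard asymptotics is zero. For all long--range powers we also obtain strong convergence of the rescaled density. For $p\le 1+1/n$ we find the exact growth rate of $\|(x+it\nabla)u\|_{L^2}$. The proofs rest on a virial inequality whose multiplier is an optimal transport map built from the solution.
\end{abstract}

\maketitle

\section{Introduction}

We consider, in any dimension $n\ge1$, the Cauchy problem
\begin{equation}\label{cau}
i\partial_t u+\tfrac12\Delta u=|u|^{p-1}u,\qquad u(0)=f\in\Sigma,
\end{equation}
where $\Sigma=\{f\in H^1(\R^n):|x|f\in L^2(\R^n)\}$. No smallness or symmetry is assumed. Throughout, the power is long--range:
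\begin{equation}\label{range}
1<p\le 1+\frac2n,\qquad\hbox{that is}\qquad \sigma:=\frac{n(p-1)}2\in(0,1].
\end{equation}
It is classical that \eqref{cau} has a unique solution $u\in C(\R;\Sigma)$, that its mass is conserved, and that the pseudo--conformal law gives
\begin{equation}\label{classical}
\|(x+it\nabla)u(t)\|_{L^2}^2\le Ct^{2-\sigma}\qquad\forall t\ge1
\end{equation}
(see \cite{GV}, \cite{Ca}). By time reversal it is enough to discuss $t\to+\infty$.

For the linear equation with a short--range potential $V(x)$, Vega and Visciglia \cite{VV} turned the Morawetz and local smoothing inequalities into asymptotic identities, and deduced lower bounds and uniqueness results. Their two inputs are the limit $\|(x/t+i\nabla)u(t)\|_{L^2}\to0$ and the completeness of the wave operators. Equation \eqref{cau} is a Schr\"odinger equation with potential $V=|u|^{p-1}$, whose expected size on a ray $x=t\xi$ is $t^{-\sigma}$. The first input follows from \eqref{classical}. The second holds for the powers $1+2/n<p<1+4/n$ (\cite{TY}, \cite{BGTV}), but under \eqref{range} no nonzero solution is asymptotically free (\cite{Ba}, \cite{Ca}).

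In the linear long--range theory the remedy is due to Dollard \cite{Do}: one adds to the phase the integral of the potential along free rays. In our case this integral is
\begin{equation}\label{phase}
\Phi(t,\xi)=\int_1^t|u(\tau,\tau\xi)|^{p-1}\,d\tau .
\end{equation}
Dollard's correction is adequate for smooth potentials that decay faster than $|x|^{-1/2}$ and whose derivatives decay correspondingly (see \cite{DG}). For the potential generated by a large solution of \eqref{cau} no such pointwise information is available. Our main result says that completeness nevertheless holds in the same range, $\sigma>1/2$.

\begin{thm}\label{main}
Let $n\ge1$, $1+\frac1n<p\le1+\frac2n$ and $f\in\Sigma$, and let $u$ solve \eqref{cau}. Then there exists $f_+\in H^1(\R^n)$ such that
\begin{equation}\label{dollard}
\lim_{t\to\infty}\Big\|u(t)-(it)^{-\frac n2}\,e^{i\frac{|x|^2}{2t}-i\Phi(t,\frac xt)}\,\hat f_+\Big(\frac xt\Big)\Big\|_{L^2}=0 .
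\end{equation}
Moreover
\begin{equation}\label{dollardH1}
\lim_{t\to\infty}\big\|u(t)-e^{it\Delta/2}e^{-i\Phi(t,-i\nabla)}f_+\big\|_{H^1}=0 .
\end{equation}
\end{thm}

The exponent $1+1/n$ cannot be lowered. Below it we have a uniqueness result, which is to Dollard's asymptotics what the theorem of \cite{Ba} is to free asymptotics.

\begin{thm}\label{unique}
Let $n\ge1$, $1<p<1+\frac1n$ and $f\in\Sigma$, and let $u$ solve \eqref{cau}. If \eqref{dollard} holds for some $f_+\in L^2(\R^n)$, then $u\equiv0$.
\end{thm}

\begin{remark}
Most earlier work concerns $p=1+2/n$. Solutions with prescribed small asymptotic data were constructed in \cite{Oz} and \cite{GiO}, and small initial data were treated in \cite{HN} for $n\le3$. For large initial data, the case $n=1$ is covered by inverse scattering (\cite{DZ}; see \cite{Ch} for $L^2$ data). A special class of oscillating data is treated in all dimensions in \cite{CN}. Completeness for $n=1,2$ is obtained in \cite{GO} under a control of the $L^\infty$ norm of the solution; for $n=2$ see also \cite{GO2}.

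For $p<1+2/n$, the recent papers \cite{KM} and \cite{SW} construct solutions with prescribed asymptotics. For arbitrary initial data in that range, the closest result we know is the weak convergence of the rescaled density, see \cite{CCH}.
\end{remark}

\begin{remark}\label{remphase}
As in the linear theory, the phase \eqref{phase} is computed from the potential, and so here it depends on the solution. Its leading term depends only on $f_+$. If $\sigma<1$, then $(1-\sigma)t^{\sigma-1}\Phi\to|\hat f_+|^{p-1}$ locally in measure on $\{\hat f_+\ne0\}$. If $\sigma=1$, then $\Phi-|\hat f_+|^{p-1}\log t$ converges in the same sense, so that $\Phi$ can be replaced by the logarithmic phase of \cite{Oz} after a change of the argument of $\hat f_+$. Both facts are checked in section \ref{secmain}. For $\sigma<1$ we do not claim that $\Phi$ can be replaced by its leading term.
\end{remark}

Both theorems rely on an improvement of \eqref{classical} that holds for all long--range powers. Set
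\begin{equation}\label{alpha}
\alpha=\sigma\quad\hbox{if }\sigma\le\tfrac12,\qquad\qquad
\alpha=1-\sigma+\tfrac{2\sigma-1}{8}\quad\hbox{if }\sigma>\tfrac12 .
\end{equation}

\begin{thm}\label{bounds}
Assume \eqref{range} and $f\in\Sigma$, and let $u$ solve \eqref{cau}. Then
\begin{equation}\label{upper}
\|(x+it\nabla)u(t)\|_{L^2}^2\le Ct^{2-\sigma-\alpha}\qquad\forall t\ge1 .
\end{equation}
There is a function $\nu\ge0$ such that $t^n|u(t,t\xi)|^2\to\nu(\xi)$ in $L^1((1+|\xi|^2)d\xi)$, and also in $L^{(p+1)/2}$ at the rate $t^{-\alpha/2}$. If $\sigma<1$ and $f\neq0$, then
\begin{equation}\label{lower}
\liminf_{t\to\infty}\,t^{\sigma-1}\|(x+it\nabla)u(t)\|_{L^2}>0 .
\end{equation}
\end{thm}

\begin{remark}
For $\sigma\le1/2$ the bounds \eqref{upper} and \eqref{lower} match. Consequently, for every nonzero solution,
\begin{equation}\label{criterion}
\int_1^\infty\Big\|\Big(\frac xt+i\nabla\Big)u(t)\Big\|_{L^2}^2dt<\infty
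\quad\Longleftrightarrow\quad p>1+\frac1n .
\end{equation}
This is the origin of the threshold. At the endpoint $p=1+1/n$ the integral diverges, but we do not prove that \eqref{dollard} fails there.
\end{remark}

\begin{remark}
In the setting of theorem \ref{main} we have $\nu=|\hat f_+|^2$. Hence
$$\lim_{t\to\infty}\int\frac{|x|}t|u(t,x)|^2dx=\int|\xi||\hat f_+(\xi)|^2d\xi,$$
which is the nonlinear long--range form of the identity in \cite[Theorem 1.2]{VV}.
\end{remark}

\begin{remark}
The multipliers in \cite{VV} are gradients of fixed functions. Ours is $x-\nabla\phi$, where $\nabla\phi$ transports the density to the result of one minimizing step, in the sense of \cite{JKO}, for the potential energy. The nonlinear term is then controlled by McCann's displacement convexity \cite{Mc}, and the bilaplacian term turns out to have the right sign. That sign comes from differentiating the Monge--Amp\`ere equation twice, a computation of the kind used in \cite{Ko}. The reading of the Schr\"odinger equation as Newton's law in Wasserstein space is taken from \cite{vR}. The Lyapunov functions of section \ref{secbounds} are modelled on those used for inertial gradient dynamics in \cite{SBC}, \cite{ACR}, \cite{AP}.

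The second ingredient is a local average of the solution whose argument turns at exactly Dollard's rate, up to errors that are \emph{quadratic} in the fluctuations. This cancellation is what allows us to use the whole range in \eqref{criterion}.
\end{remark}

Section \ref{secvirial} contains the virial inequality. Theorem \ref{bounds} is deduced from it in section \ref{secbounds}. Theorems \ref{main} and \ref{unique} are proved in sections \ref{secmain} and \ref{secunique}.

\medskip
\noindent{\bf Notations.} We write $\hat f(\xi)=(2\pi)^{-n/2}\int e^{-ix\cdot\xi}f\,dx$ and $\|\cdot\|=\|\cdot\|_{L^2}$. We set
$$\beta=\frac{p-1}2=\frac\sigma n\le1,\qquad\gamma=1+\beta,\qquad F(\rho)=\frac{\rho^\gamma}\gamma,\qquad \U(\rho)=\int F(\rho).$$
For matrices, $A:B=\tr(AB^T)$, and $D^2$ is the Hessian. A density is a nonnegative integrable function, and $W_2$ is the quadratic Wasserstein distance between densities of equal mass. Constants $C,c>0$ may depend on $n$, $p$ and $f$. We assume $f\ne0$, since otherwise there is nothing to prove.

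\section{The conformal frame and a virial inequality}\label{secvirial}

Define $v$ by
$$u(t,x)=(it)^{-n/2}e^{i|x|^2/2t}\,\overline{v(1/t,x/t)}.$$
Then $v\in C((0,\infty);\Sigma)$, $\|\nabla v(1/t)\|=\|(x+it\nabla)u(t)\|$, and
\begin{equation}\label{eqv}
i\partial_sv+\tfrac12\Delta v=g(s)|v|^{2\beta}v,\qquad g(s)=s^{\sigma-2}.
\end{equation}
The limit $t\to\infty$ becomes $s\to0$. The functions $\rho=|v|^2$ and $m=\Im(\bar v\nabla v)$ satisfy, in the sense of distributions,
\begin{equation}\label{laws}
\partial_s\rho+\dv m=0,\qquad
\partial_sm+\dv\Re(\nabla\bar v\otimes\nabla v)-\tfrac14\nabla\Delta\rho+\beta g\nabla F(\rho)=0 .
\end{equation}
The pseudo--conformal law \cite[Chapter 7]{Ca} reads
\begin{equation}\label{pc}
H'=(2-\sigma)\frac Ks,\qquad\hbox{where}\quad K=\frac{\|\nabla v\|^2}{2g},\quad H=K+\U(\rho).
\end{equation}

To avoid questions of regularity we transport smooth positive densities on a flat torus $\T$. We use two standard facts (\cite{CE}; \cite[Sections 1.3.2 and 7.2.2]{Sa}). Let $r$ be a smooth positive density on $\T$ and let $\mu$ be a density of the same mass.

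\smallskip
(T1) There are Lipschitz functions $\psi,\tilde\psi$ with $\psi(x)+\tilde\psi(y)\le\frac12\operatorname{dist}(x,y)^2$ everywhere, and equality on the support of the optimal plan between $r$ and $\mu$. The optimal map from $\mu$ to $r$ is $y-\nabla\tilde\psi(y)$. For any density $\mu'$ of the same mass, the right derivative of $\frac12W_2^2(r,\mu+\tau(\mu'-\mu))$ at $\tau=0$ is $\int\tilde\psi\,(\mu'-\mu)$.

\smallskip
(T2) If $\mu$ is positive and of class $C^{k,\theta}$, with $k\ge0$ and $0<\theta<1$, then $\tilde\psi\in C^{k+2,\theta}$ and $y-\nabla\tilde\psi(y)$ is a diffeomorphism. Its inverse is $\nabla\phi$, where $\phi$ is convex, $x-\nabla\phi$ is periodic, and $r=\mu(\nabla\phi)\det D^2\phi$.

\begin{lem}\label{jko}
Let $r$ be smooth and positive on $\T$ and let $\lambda>0$. Among the densities with the mass of $r$, the functional $\frac12W_2^2(r,\mu)+\lambda\U(\mu)$ has a unique minimizer $r_*$, which is smooth and positive. Let $\nabla\phi$ be the optimal map from $r$ to $r_*$ and let $A=D^2\phi$. Then
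\begin{gather}
\int r\,A:D^2\log r\le0,\label{sign}\\
\U(r)-\U(r_*)\ge\lambda^{-1}W_2^2(r,r_*),\label{gain}
\end{gather}
and for every density $\mu$ with the mass of $r$,
\begin{equation}\label{flat}
c\,\|\mu^{\gamma/2}-r_*^{\gamma/2}\|^2\le\U(\mu)-\U(r_*)+\frac{W_2^2(r,\mu)}{2\lambda},\qquad c=c(\gamma)>0 .
\end{equation}
\end{lem}

\begin{proof}
Existence and uniqueness follow from weak compactness in $L^\gamma$ and strict convexity. By (T1), minimality gives $\lambda r_*^\beta=(C-\tilde\psi)_+$ for a constant $C$.

If $(x,y)$ lies in the support of the optimal plan, then $\psi(x)+\tilde\psi(y)\ge0\ge\psi(x)+\tilde\psi(x)$. Therefore the set $\{\tilde\psi>\tau\}$ has at least as much $r_*$--mass as $r$--mass. Letting $\tau\uparrow\max\tilde\psi$ we get $\min r_*\ge\min r>0$. Thus
$$q:=\lambda r_*^\beta=C-\tilde\psi ,$$
and $r_*$ is smooth by repeated use of (T2). The inverse of $\nabla\phi$ is $y+\nabla q(y)$. In particular $A^{-1}=I+D^2q$ at corresponding points.

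\smallskip
\emph{Proof of \eqref{sign}.}
Put $l=\log r_*$, so that $\log r=l(\nabla\phi)+\log\det A$. The rows of the cofactor matrix of $A$ are divergence free, and hence
$$Lh:=r^{-1}\dv(rA^{-1}\nabla h)=A^{-1}:D^2h+(\nabla l)(\nabla\phi)\cdot\nabla h .$$
Differentiating the formula for $\log r$ twice we find
$$\partial_j\partial_k\log r=LA_{jk}+\big(A\,(D^2l)(\nabla\phi)\,A\big)_{jk}-\tr\big(A^{-1}\partial_jA\,A^{-1}\partial_kA\big).$$
We multiply by $rA_{jk}$, sum and integrate. The first term gives $-\sum\int rA^{-1}\nabla A_{jk}\cdot\nabla A_{jk}\le0$. The last term also gives a nonpositive quantity, because the traces form a positive semidefinite matrix.

For the middle term we use $l=\beta^{-1}\log(q/\lambda)$, which yields $D^2l\le(\beta q)^{-1}(A^{-1}-I)$. Since $a^3(a^{-1}-1)\le a^{-1}-1$ for every $a>0$,
$$\tr(A^3D^2l)\le\frac{\tr(A^{-1}-I)}{\beta q}=\frac{\Delta q}{\beta q}.$$
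We change variables and integrate by parts. As $r_*=(q/\lambda)^{1/\beta}$ and $\beta\le1$,
$$\int rA:D^2\log r\le\frac1\beta\int\frac{r_*}q\,\Delta q\,dy=-\frac1\beta\Big(\frac1\beta-1\Big)\int\frac{r_*}{q^2}|\nabla q|^2dy\le0 .$$

\emph{Proof of \eqref{gain}.}
We have $\det(I+D^2q)^{-\beta}\ge e^{-\beta\Delta q}\ge1-\beta\Delta q$ and $\beta\nabla F(r_*)=\lambda^{-1}r_*\nabla q$. Hence
$$\U(r)=\int F(r_*)\det(I+D^2q)^{-\beta}dy\ge\U(r_*)+\frac1\lambda\int r_*|\nabla q|^2dy ,$$
and the last integral is $W_2^2(r,r_*)$.

\smallskip
\emph{Proof of \eqref{flat}.}
By homogeneity, $F(a)-F(b)-b^\beta(a-b)\ge c(a^{\gamma/2}-b^{\gamma/2})^2$ for $a,b\ge0$. It remains to notice that, by (T1),
$$-\lambda\int r_*^\beta(\mu-r_*)=\int\psi r+\int\tilde\psi\mu-\tfrac12W_2^2(r,r_*)\le\tfrac12W_2^2(r,\mu).\qedhere$$
\end{proof}

We now regularize \eqref{laws}. For $0<\epsilon<1$ let $\T=\R^n/(\epsilon^{-1}\mathbf Z)^n$, let $G_\epsilon$ be the centred Gaussian of variance $\epsilon$, and let $\Gamma h$ be the periodization of $G_\epsilon*h$. Set
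$$r=\Gamma\rho,\qquad j=\Gamma m,\qquad S=\Gamma\Re(\nabla\bar v\otimes\nabla v).$$
The functions $r>0$ and $j$ are smooth in $x$ and $C^1$ in $s$. Since $\bar v\nabla v=\frac12\nabla\rho+im$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{psd}
Q:=S-\frac{j\otimes j}r-\frac{\nabla r\otimes\nabla r}{4r}\ge0,\qquad\hbox{while}\qquad\int_\T\tr S=\|\nabla v\|^2 .
\end{equation}

Fix $s_1\in(0,1)$. In this section and the next, unless we say otherwise, $o(1)$ denotes a quantity that tends to zero as $\epsilon\to0$, uniformly for $s\in[s_1,1]$. Let $\mathcal C$ be the fundamental cube centred at the origin. Then
\begin{equation}\label{approx}
\|r-\rho\|_{L^\gamma(\mathcal C)}=o(1),\quad\|\Gamma F(\rho)-F(r)\|_{L^1(\T)}=o(1),\quad\U(r)=\U(\rho)+o(1).
\end{equation}
Indeed $v([s_1,1])$ is compact in $H^1$. On any cube of side at least one we have $\|\rho\|_{L^\gamma}\le C\|v\|_{H^1}^2$, so the translates of $\mathcal C$ other than $\mathcal C$ itself contribute $o(1)$ to $r$ in $L^\gamma$. This gives the first statement. The other two follow, because $F(\rho)$ ranges over a compact subset of $L^1$.

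Let $\lambda(s)>0$ be a smooth function. At each time we apply lemma \ref{jko} to $r(s)$ and $\lambda(s)$, and we define
\begin{gather*}
h=\tfrac12W_2^2(r,r_*)+\lambda\U(r_*),\qquad N=\int_\T j\cdot(x-\nabla\phi),\\
R=\U(r)-\U(r_*),\qquad E=\lambda^{-1}W_2^2(r,r_*).
\end{gather*}
By \eqref{gain}, \eqref{psd} and \eqref{approx},
\begin{equation}\label{basic}
0\le E\le R,\qquad|N|\le\sqrt{\lambda E}\,\|\nabla v\|,\qquad H-\U(r_*)=K+R+o(1).
\end{equation}

The next proposition is our virial inequality.

\begin{prop}\label{virial}
The function $h$ is semiconcave on $[s_1,1]$. Almost everywhere $h'=N+\lambda'\U(r_*)$, and in the sense of measures
\begin{equation}\label{virineq}
h''\le2gK-gR+\lambda''\U(r_*)+o(1).
\end{equation}
\end{prop}

\begin{proof}
Fix $s_0\in[s_1,1]$, and let $r_*$ and $\phi$ be the objects at time $s_0$. Let $X_s$ be the flow of $j/r$ with $X_{s_0}(x)=x$. It carries $r(s_0)$ to $r(s)$, and therefore
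$$h(s)\le h_{s_0}(s):=\frac12\int_\T|X_s-\nabla\phi|^2\,r(s_0)\,dx+\lambda(s)\U(r_*),$$
with equality at $s=s_0$. For fixed $\epsilon$ the functions $h_{s_0}''$ are uniformly bounded, so $h=\inf_{s_0}h_{s_0}$ is semiconcave. Hence the singular part of $h''$ is nonpositive, and at almost every $s_0$ we have $h'=h_{s_0}'=N+\lambda'\U(r_*)$ and $h''\le h_{s_0}''$.

By \eqref{laws}, at time $s_0$,
$$r\ddot X=\partial_sj+\dv\frac{j\otimes j}r=-\dv\Big(Q-\frac r4D^2\log r+\beta g\,\Gamma F(\rho)\,I\Big).$$
The trace of $Q-\frac r4D^2\log r$ has integral $\|\nabla v\|^2-\int|j|^2/r$. An integration by parts thus gives
\begin{align*}
h_{s_0}''-\lambda''\U(r_*)&=\int\frac{|j|^2}r+\int r\ddot X\cdot(x-\nabla\phi)\\
&=\|\nabla v\|^2-\int A:Q+\frac14\int rA:D^2\log r+\beta g\int\Gamma F(\rho)\,(n-\tr A).
\end{align*}
The second and third terms are nonpositive by \eqref{psd} and \eqref{sign}.

For the last term let $J=\det A$ and $\omega=\max\{\sigma(1-J^{1/n}),-1\}$. Then $|\omega|\le1$. The arithmetic--geometric mean inequality and the convexity of $a\mapsto a^{-\sigma}$ give
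$$\beta(n-\tr A)\le\omega\le J^{-\beta}-1 .$$
By \eqref{approx} and the Monge--Amp\`ere equation,
$$\beta\int\Gamma F(\rho)(n-\tr A)\le\int F(r)\,\omega+o(1)\le\int F(r)(J^{-\beta}-1)+o(1)=-R+o(1).$$
Since $\|\nabla v\|^2=2gK$, this proves \eqref{virineq}.
\end{proof}

\section{Proof of theorem \ref{bounds} and some consequences}\label{secbounds}

Let us define
\begin{equation}\label{delta}
\delta(s)=s^{1-\sigma}\inf_\phi\Big\|\nabla v(s)-i\frac\sigma s(x-\nabla\phi)v(s)\Big\| ,
\end{equation}
where $\phi$ ranges over the smooth convex functions on $\R^n$ such that $x-\nabla\phi$ is bounded. The function $\delta$ is upper semicontinuous, hence measurable.

\begin{prop}\label{decay}
For $0<s',s''\le s\le1$ and $z\in\R^n$ we have
\begin{gather}
K(s)\le Cs^\alpha,\label{Kdecay}\\
\big\||v(s',\cdot+z)|^\gamma-|v(s'')|^\gamma\big\|^2\le C\big(s^\alpha+s^{-\sigma}|z|^2\big).\label{modulus}
\end{gather}
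If $\sigma<1/2$, then in addition
\begin{equation}\label{dissip}
\int_0^1\delta(s)^2\,\frac{ds}s<\infty .
\end{equation}
\end{prop}

\begin{proof}
We take $\lambda=\Lambda s^\sigma/\sigma$, with a constant $\Lambda$ to be chosen. Then $\lambda'=\Lambda s^{\sigma-1}$ and $\lambda''=-(1-\sigma)\Lambda g$. Let
$$\mathcal B=\lambda'H-h'=\Lambda s^{\sigma-1}(K+R)-N+o(1).$$
By \eqref{pc}, \eqref{basic} and \eqref{virineq},
\begin{equation}\label{Bprime}
\mathcal B'\ge g\big[(\Lambda-2)K+(1-(1-\sigma)\Lambda)R\big]-o(1).
\end{equation}
We first prove that, with $C$ independent of $s_1$ and $\epsilon$,
\begin{equation}\label{KR}
K+R\le Cs^\alpha+o(1)\qquad\hbox{a.e. in }[s_1,1].
\end{equation}
We will use that $K+R\le H(1)+o(1)$.

\smallskip
\emph{First case: $\sigma>1/2$.}
Choose $\Lambda=3/(2-\sigma)\in(2,3]$. Both coefficients in \eqref{Bprime} are then equal to $(2\sigma-1)/(2-\sigma)$. By \eqref{basic},
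$$|N|\le s^{\sigma-1}\sqrt{2\Lambda KR/\sigma}\le s^{\sigma-1}\sqrt\Lambda\,(K+R),$$
and so
$$\tfrac12s^{\sigma-1}(K+R)-o(1)\le\mathcal B\le5s^{\sigma-1}(K+R)+o(1).$$
With $\kappa=(2\sigma-1)/8$ we deduce $(s^{-\kappa}\mathcal B)'\ge-o(1)$. Integration from $s$ to $1$ gives \eqref{KR}.

\smallskip
\emph{Second case: $\sigma\le1/2$.}
Choose $\Lambda=1/(1-\sigma)$ and put $\tilde N=sN/\lambda$. Let
$$\mathcal A=H-h/\lambda=K+R-\tfrac12E+o(1),\qquad\hbox{so that}\qquad s\mathcal A'=(2-\sigma)K-\tilde N+\tfrac\sigma2E .$$
We also have $\sigma(1-\sigma)s^{1-\sigma}\mathcal B=\sigma(K+R)-\tilde N+o(1)$. From these formulas and \eqref{Bprime},
\begin{align*}
s^{1+\sigma}\big(s^{-\sigma}\mathcal A\big)'&=2(1-\sigma)K-\tilde N+\sigma E-\sigma R+o(1),\\
s^{1+\sigma}\big(\sigma(1-\sigma)s^{1-2\sigma}\mathcal B\big)'&\ge(1-2\sigma)(\sigma R-\tilde N)-o(1).
\end{align*}
Define
$$\mathcal L=(1-2\sigma)s^{-\sigma}\mathcal A+\sigma(1-\sigma)s^{1-2\sigma}\mathcal B,\qquad\mathcal D=2(1-\sigma)K-2\tilde N+\sigma E .$$
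We obtain
\begin{equation}\label{L}
s^{1+\sigma}\mathcal L'\ge(1-2\sigma)\mathcal D-o(1),\qquad
s^\sigma\mathcal L=\tfrac12\mathcal D+(1-\sigma)\big(R-\tfrac12E\big)+o(1).
\end{equation}
The quantity $\mathcal D$ is a sum of squares. Indeed, with $\xi=\frac\sigma s(x-\nabla\phi)$,
$$\frac{\mathcal D}{(1-\sigma)s^{2-\sigma}}=\int_\T\big(\tr S-2j\cdot\xi+r|\xi|^2\big)=\int G_\epsilon(z)\,\|\nabla v-i\xi(\cdot+z)v\|^2dz .$$
Each field $\xi(\cdot+z)$ is admissible in \eqref{delta}, so $\mathcal D\ge(1-\sigma)s^\sigma\delta^2$. Moreover, by \eqref{basic}, $K\le C(\mathcal D+E)$ and $\mathcal D\le C(K+E)$. Thus $s^\sigma\mathcal L$ is comparable to $K+R$, up to $o(1)$. Integrating the inequality in \eqref{L} we get \eqref{KR} and
$$(1-2\sigma)\int_{s_1}^1\delta^2\,\frac{ds}s\le C+o(1).$$

In both cases we now let $\epsilon\to0$ along a sequence, and then $s_1\to0$. This proves \eqref{Kdecay} and \eqref{dissip}.

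\smallskip
\emph{Proof of \eqref{modulus}.}
Let $s_1\le s'\le s$ and $\mu=r(s',\cdot+z)$. By \eqref{pc} we have $\U(\mu)\le H(s)+o(1)$. Using the flow of $j/r$, \eqref{psd} and \eqref{Kdecay},
$$W_2(r(s),\mu)\le\int_{s'}^s\|\nabla v\|\,d\tau+|z|\,\|f\|\le C\big(s^{(\sigma+\alpha)/2}+|z|\big).$$
Hence, by \eqref{flat} and \eqref{KR}, for almost every $s$,
$$\|\mu^{\gamma/2}-r_*(s)^{\gamma/2}\|^2\le C(s^\alpha+s^{-\sigma}|z|^2)+o(1).$$
The same holds for $\mu=r(s'')$, with $z=0$. We apply the triangle inequality and let $\epsilon\to0$, using \eqref{approx}. The result extends to all $s$ by continuity.
\end{proof}

\begin{proof}[Proof of theorem \ref{bounds}]
Estimate \eqref{upper} is \eqref{Kdecay}. By \eqref{modulus}, $|v(s)|^\gamma$ has a limit $\nu^{\gamma/2}$ in $L^2$ as $s\to0$, and
\begin{equation}\label{nu}
\big\||v(s',\cdot+z)|^\gamma-\nu^{\gamma/2}\big\|^2\le C\big(s^\alpha+s^{-\sigma}|z|^2\big),\qquad0<s'\le s\le1 .
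\end{equation}
H\"older's inequality then gives $\|\rho(s)-\nu\|_{L^\gamma}\le Cs^{\alpha/2}$.

By the continuity equation, for $a\ge0$ and $s<s_0$,
$$\|(|y|-a)_+v(s)\|\le\|(|y|-a)_+v(s_0)\|+\int_0^{s_0}\|\nabla v\|\,d\tau .$$
The right hand side is small if $s_0$ is small and then $a$ is large. Therefore $\rho(s)\to\nu$ in $L^1((1+|y|^2)dy)$. In particular $\int\nu=\|f\|^2>0$.

Finally let $\sigma<1$ and $\varphi\in C_0^\infty(\R^n;\R^n)$. We have $\|\nabla v\|^2/g\to0$ as $s\to0$. Hence \eqref{laws} gives
$$\frac1g\,\frac d{ds}\int m\cdot\varphi\longrightarrow\beta\int F(\nu)\dv\varphi\qquad\hbox{as }s\to0 ,$$
and by integration
\begin{equation}\label{momentum}
\lim_{s\to0}s^{1-\sigma}\int m(s)\cdot\varphi=-\frac\beta{1-\sigma}\int F(\nu)\dv\varphi .
\end{equation}
The function $F(\nu)$ is integrable and nonzero, so it is not constant. Thus the right hand side is nonzero for some $\varphi$. Since $\|m\|_{L^1}\le\|f\|\,\|\nabla v\|$, we get \eqref{lower}.
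\end{proof}

\section{Proof of theorem \ref{main}}\label{secmain}

In the conformal frame Dollard's phase is
$$\Theta(s,y)=\Phi(1/s,y)=\int_s^1g(\tau)|v(\tau,y)|^{2\beta}d\tau ,$$
which is finite for almost every $y$. The limit \eqref{dollard} says that $v(s)e^{-i\Theta(s)}$ converges in $L^2$, as $s\to0$, to the complex conjugate of $\hat f_+$.

We have no estimate on $\nabla\Theta$, so we work at a fixed point $y$. The two lemmas below hold for all $\sigma\in(0,1]$. Fix $M\ge1$ and let
$$Y=Y_M=\{y:|y|\le M,\ M^{-1}\le\nu(y)\le M\}.$$
From now on constants may also depend on $M$.

Let $\eta$ be the kernel of $(1-\Delta)^{-1}$. Both $\eta$ and $\eta*\eta$ are positive and radially decreasing, with integral one and finite second moment. The kernel $\eta_\ell=\ell^{-n}\eta(\cdot/\ell)$ has symbol $(1+\ell^2|\xi|^2)^{-1}$, and therefore
\begin{equation}\label{kernel}
\ell^2\eta_\ell*\Delta v=\eta_\ell*v-v,\qquad\ell\partial_\ell\eta_\ell=2(\eta_\ell*\eta_\ell-\eta_\ell).
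\end{equation}
For $y\in Y$ we choose $\ell=\ell(s,y)$ by
\begin{equation}\label{ell}
\frac1{4\ell^2}=\beta g(s)\nu(y)^\beta .
\end{equation}
The exact constant in \eqref{ell} is essential. On $Y$ we have $\ell\le\ell_0\le C\ell$, where $\ell_0$ is a fixed multiple of $s^{1-\sigma/2}$. Hence
\begin{equation}\label{dom}
\eta_\ell\le C\eta_{\ell_0},\qquad\eta_\ell*\eta_\ell\le C\eta_{\ell_0}*\eta_{\ell_0}.
\end{equation}

At a given point $(s,y)$ we write $v_z=v(s,y+z)$. For a function $k$ of $z$ we put
$$\langle k\rangle=\int\eta_\ell(z)k(z)\,dz,\qquad\mathcal Q[k]=\frac1{4\ell^2}\big(\langle|k|^2\rangle-2|\langle k\rangle|^2\big).$$
The averaged wave and its corrected version are
$$w=\langle v_z\rangle,\qquad b=we^{-i\Theta}.$$
They do not depend on $M$. Fluctuations are measured by
\begin{align*}
\e={}&\int(\eta_\ell+\eta_\ell*\eta_\ell)(z)\Big[|v_z-v_0|^2+\big(|v_z|^\gamma-\nu(y)^{\gamma/2}\big)^2\Big]dz\\
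&+\big(|v_0|^\gamma-\nu(y)^{\gamma/2}\big)^2 .
\end{align*}

\begin{lem}\label{small}
We have $\int_Y\e\,dy\le Cs^{\alpha'}$, where $\alpha'=\sigma$ if $\sigma\le1/2$, and $\alpha'>1-\sigma$ if $\sigma>1/2$.
\end{lem}

\begin{proof}
We use \eqref{dom}, the bound $\|v(\cdot+z)-v\|\le|z|\,\|\nabla v\|$, \eqref{Kdecay} and \eqref{nu}. For every $\tilde s\in[s,1]$ they give
$$\int_Y\e\,dy\le C\big(s^\alpha+\tilde s^{\,\alpha}+\tilde s^{\,-\sigma}s^{2-\sigma}\big).$$
If $\sigma\le1/2$ take $\tilde s=s$. If $\sigma>1/2$ take $\tilde s=s^\theta$, with $0<\theta<1$ and $\theta\alpha>1-\sigma$.
\end{proof}

\begin{lem}\label{ode}
For almost every $y\in Y$ the function $s\mapsto b(s,y)$ is locally absolutely continuous on $(0,1]$, and
\begin{equation}\label{close}
|w-v_0|+\big||b|-\sqrt\nu\big|\le C\sqrt\e .
\end{equation}
Almost everywhere on the set where $|b|^2\le2\nu$,
\begin{gather}
\big|\partial_s|b|^2\big|\le Cg(\sqrt\e+\e),\label{mod}\\
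\Big|\Im(\bar b\,\partial_sb)+\mathcal Q[v_z-v_0]\Big|\le Cg\big\langle(|v_z|-|v_0|)^2\big\rangle^{1/2}\sqrt\e+C\frac{\sqrt\e}s .\label{arg}
\end{gather}
\end{lem}

\begin{proof}
Estimate \eqref{close} follows from the definition of $\e$, since $\gamma\ge1$ and $\nu\ge1/M$.

We average \eqref{eqv} against $\eta_\ell$ and use \eqref{kernel}. Since $\partial_s\ell/\ell=O(1/s)$ and $\partial_s\Theta=-g|v_0|^{2\beta}$, we get
\begin{equation}\label{eqb}
ie^{i\Theta}\partial_sb=Z+O\Big(\frac{\sqrt\e}s\Big),\qquad
Z=\frac{v_0-w}{2\ell^2}+g\big\langle(|v_z|^{2\beta}-|v_0|^{2\beta})v_z\big\rangle .
\end{equation}
To justify this, mollify \eqref{eqv} in space first. The resulting formula for $\partial_sw$ passes to the limit in $L^2(Y)$, locally uniformly in $s$. Indeed $v$ and $|v|^{2\beta}v$ are continuous in $s$ with values in $L^2$, and the averages are bounded from $L^2$ to $L^2(Y)$ by \eqref{dom}. This also gives the absolute continuity.

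Assume $|w|^2\le2\nu$. By \eqref{eqb}, up to errors $O(\sqrt\e/s)$,
$$\partial_s|b|^2=2\Im(\bar wZ),\qquad\Im(\bar b\,\partial_sb)=-\Re(\bar wZ).$$
Let
$$d=|v_z-w|+\big||v_z|^\gamma-\nu^{\gamma/2}\big|+\big||v_0|^\gamma-\nu^{\gamma/2}\big| ,$$
so that $\langle d^2\rangle\le C\e$. With $a=\max\{|v_z|,|v_0|\}$ we have $a+a^{2\beta}\le C(1+d)$, because $2\beta\le\gamma$. Hence
\begin{equation}\label{elem}
\big||v_z|^{2\beta}-|v_0|^{2\beta}\big|\,|v_z|+\big||v_z|^2-|v_0|^2\big|\le C\big||v_z|-|v_0|\big|(1+d).
\end{equation}
(If $|v_z|$ and $|v_0|$ are within a factor two, use the mean value theorem. Otherwise $a\le2||v_z|-|v_0||$.) It follows that $|Z|\le Cg(\sqrt\e+\e)$. Since $1/s\le g$, this proves \eqref{mod}.

For \eqref{arg} we use the identities
\begin{gather*}
2\Re\big(\bar w(v_0-w)\big)=|v_0|^2-|w|^2-|v_0-w|^2,\\
|w|^2=\langle|v_z|^2\rangle-\langle|v_z-v_0|^2\rangle+|w-v_0|^2 .
\end{gather*}
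Together with \eqref{ell} they give $\Re(\bar wZ)=\mathcal Q[v_z-v_0]+g\langle X\rangle$, where
$$X=\big(|v_z|^{2\beta}-|v_0|^{2\beta}\big)\Re(\bar wv_z)-\beta\nu^\beta\big(|v_z|^2-|v_0|^2\big).$$
We claim that $|X|\le C\big||v_z|-|v_0|\big|\,d$. If $d$ is less than a small constant, then $|v_z|^2$, $|v_0|^2$ and $\Re(\bar wv_z)$ are all equal to $\nu+O(d)$. The mean value theorem then shows that the leading terms in $X$ cancel, and the claim follows. For larger $d$ the claim follows from \eqref{elem}. The Cauchy--Schwarz inequality now yields \eqref{arg}.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
\emph{Proof of \eqref{dollard}.}
Since $\sigma>1/2$, lemma \ref{small} and Fubini's theorem show that, for almost every $y\in Y$,
\begin{equation}\label{finite}
\int_0^1\Big(g\e+\frac{\sqrt\e}s\Big)ds<\infty .
\end{equation}
Fix such a point, and let $P(s)=\min\{(|b|^2/\nu-1)^2,1\}$. By \eqref{close} and \eqref{mod},
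$$|P'|\le C\min\{1,\sqrt\e\}\,g(\sqrt\e+\e)\le Cg\e .$$
So $P$ has a limit as $s\to0$. Since $\int_0^1g=\infty$, \eqref{finite} forces $\liminf_{s\to0}\e=0$, and by \eqref{close} the limit of $P$ is zero. Therefore $|b|^2\to\nu(y)>0$.

For small $s$ we can then choose a continuous argument of $b$. By \eqref{arg} its derivative is $O(g\e+\sqrt\e/s)$, which is integrable. Hence $b(s,y)$ has a limit $b_0(y)$, with $|b_0|^2=\nu$.

As $M$ is arbitrary, this defines $b_0$ almost everywhere on $\{\nu>0\}$. We set $b_0=0$ elsewhere. By \eqref{close} and lemma \ref{small}, $ve^{-i\Theta}\to b_0$ in measure on each $Y_M$. Since also $|v|^2\to|b_0|^2$ in $L^1$, the convergence holds in $L^2(\R^n)$. This is \eqref{dollard} with $\hat f_+=\bar b_0$. We have $f_+\in H^1$ because $\int|y|^2\nu<\infty$.

\smallskip
\emph{Proof of \eqref{dollardH1}.}
With $s=1/t$, the Fourier transform of $e^{-it\Delta/2}u(t)$ is $e^{is\Delta/2}\bar v(s)$. By \eqref{Kdecay},
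$$\|e^{is\Delta/2}\bar v-\bar v\|\le C\sqrt s\,\|\nabla v\|\to0 .$$
Hence $U(t)=e^{i\Phi(t,-i\nabla)}e^{-it\Delta/2}u(t)$ tends to $f_+$ in $L^2$. Moreover, by theorem \ref{bounds},
$$\|\nabla U(t)\|=\|\nabla u(t)\|=\|yv(s)\|+O(s\|\nabla v(s)\|)\longrightarrow\Big(\int|y|^2\nu\Big)^{1/2}=\|\nabla f_+\| .$$
So $U(t)\to f_+$ in $H^1$. This is \eqref{dollardH1}, because Fourier multipliers of modulus one are unitary on $H^1$.
\end{proof}

To verify remark \ref{remphase}, note that $||v|^{2\beta}-\nu^\beta|\le C||v|^\gamma-\nu^{\gamma/2}|$ on $Y$. By \eqref{nu} this gives $\||v(s)|^{2\beta}-\nu^\beta\|_{L^1(Y)}\le Cs^{\alpha/2}$. It suffices to multiply by $g$ and integrate in $s$.

\section{Proof of theorem \ref{unique}}\label{secunique}

Let $\sigma<1/2$ and $f\ne0$. Assume, by contradiction, that $ve^{-i\Theta}\to b_0$ in $L^2$. Then $|b_0|^2=\nu$. We will show that the argument of $b$ drifts in one direction at a rate that is not integrable.

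By \eqref{momentum} and \eqref{Kdecay} there are constants $c_1,C_1>0$ and a field $\varphi\in C_0^\infty$, with $|\varphi|\le1$, such that for small $s$
\begin{equation}\label{c1}
\Big|\int m\cdot\varphi\Big|\ge3c_1s^{\sigma-1},\qquad\|\nabla v\|\le C_1s^{\sigma-1}.
\end{equation}
We fix $M$ so large that $C_1(\int_{\R^n\setminus Y}\nu)^{1/2}<c_1$. By \eqref{close} and lemma \ref{small}, $b\to b_0$ in measure on $Y$.

In this section $o(1)$ refers to the limit $s+\delta(s)\to0$. For each $s$ we choose $\phi$ in \eqref{delta} so that the field $\xi=\frac\sigma s(y-\nabla\phi)$ satisfies $\|\nabla v-i\xi v\|\le(\delta(s)+s)s^{\sigma-1}$. We use $\xi$ only at fixed times. When $s+\delta(s)\le1$,
\begin{equation}\label{xi}
\|\nabla v-i\xi v\|=o(1)s^{\sigma-1},\qquad\int\rho|\xi|^2\le Cs^{2\sigma-2}.
\end{equation}

The next lemma says that, on the scale $\ell$, the solution is close to a plane wave.

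\begin{lem}\label{plane}
Let $\rr=\big\langle|v_z-e^{i\xi(y)\cdot z}v_0|^2\big\rangle$. Then $\int_Y\rr\,dy=o(1)s^\sigma$.
\end{lem}

\begin{proof}
Fix $z\ne0$ and let $e=z/|z|$. Integrating along the segment from $y$ to $y+z$ we get, for almost every $y$,
$$|v_z-e^{i\xi(y)\cdot z}v_0|\le|z|\int_0^1|\nabla v-i\xi v|(y+\theta z)\,d\theta+2|v_0|\,\pi(y,z),$$
where
$$\pi(y,z)=\min\Big\{1,\sup_{0\le\theta\le1}\big|z\cdot(\xi(y+\theta z)-\xi(y))\big|\Big\}.$$
By \eqref{dom} and \eqref{xi}, the first term contributes at most $C\ell_0^2\|\nabla v-i\xi v\|^2=o(1)s^\sigma$ to $\int_Y\rr$.

For the second term let $Y'=\{y\in Y:|y-\nabla\phi(y)|\le1\}$. By \eqref{xi}, $\int_{Y\setminus Y'}\rho\le Cs^{2\sigma}$. By lemma \ref{small}, for $a\ge2M$,
$$\int_{Y\cap\{\rho>a\}}\rho\le Ca^{-\beta}\int_Y\e\le Ca^{-\beta}s^\sigma .$$
By convexity $\partial_e\phi$ is nondecreasing on lines parallel to $e$. Therefore
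$$\pi(y,z)\le\min\Big\{1,\frac{|z|}s\big(|z|+D(y)\big)\Big\},\qquad D(y)=\partial_e\phi(y+z)-\partial_e\phi(y)\ge0 .$$
On $Y'$ we have $|\partial_e\phi|\le M+1$. We truncate $\partial_e\phi$ at the levels $\pm(M+2)$ and integrate the increments of this bounded monotone function on each line. This gives $\int_{Y'}\min\{1,D\}\,dy\le C|z|$, and hence
$$\int_{Y'}\pi(y,z)\,dy\le C\Big(|z|+\frac{|z|^2}s\Big).$$
The average of the right hand side against $\eta_{\ell_0}$ is at most $Cs^{1-\sigma}$. Collecting the estimates,
$$\int_Y\rr\,dy\le o(1)s^\sigma+Cs^{2\sigma}+Ca^{-\beta}s^\sigma+Ca\,s^{1-\sigma}.$$
Since $\sigma<1/2$ and $a$ is arbitrarily large, the lemma follows.
\end{proof}

\begin{proof}[Proof of theorem \ref{unique}]
\emph{The rate of rotation.}
For a plane wave the form $\mathcal Q$ can be computed from the symbol of $\eta_\ell$:
$$\mathfrak p:=\mathcal Q\big[(e^{i\xi(y)\cdot z}-1)v_0\big]=\frac{\rho|\xi|^2}{2(1+\ell^2|\xi|^2)^2}\ge0 .$$
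Since $\mathcal Q$ is quadratic, $|\mathcal Q[v_z-v_0]-\mathfrak p|\le Cg\sqrt\rr(\sqrt\e+\sqrt\rr)$. We also have $\langle(|v_z|-|v_0|)^2\rangle\le\rr$. Hence \eqref{arg} and lemmas \ref{small} and \ref{plane} give
\begin{equation}\label{rot}
\int_{Y\cap\{|b|^2\le2\nu\}}\big|\Im(\bar b\,\partial_sb)+\mathfrak p\big|\,dy=o(1)s^{2\sigma-2}.
\end{equation}
Here we used that $\int_Y\sqrt\e/s\le Cs^{\sigma/2-1}=o(1)s^{2\sigma-2}$.

\smallskip
\emph{A bounded quantity that detects the rotation.}
Fix $\chi\in C_0^\infty((\frac12,2))$ with $0\le\chi\le1$ and $\chi=1$ near $1$. Given $0<\varepsilon<1$, let $\zeta$ be a smooth $2\pi$--periodic function such that
$$|\zeta|\le\varepsilon,\qquad-\varepsilon\le\zeta'\le1,\qquad\zeta'=1\hbox{ near }0 .$$
Define
$$\Psi(s)=\int_Y\chi\big(|b|^2/\nu\big)\,\zeta\big(\arg(b\bar b_0)\big)\,dy .$$
This function is bounded and locally absolutely continuous, and
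$$-\Psi'=-\int_Y\chi\zeta'\,\frac{\Im(\bar b\,\partial_sb)}{|b|^2}\,dy-\int_Y\chi'\zeta\,\frac{\partial_s|b|^2}\nu\,dy .$$
Where $\chi'\ne0$ we have $\e\ge c$ by \eqref{close}. So, by \eqref{mod} and lemma \ref{small}, the second integral is bounded by $C\varepsilon g\int_Y\e\le C\varepsilon s^{2\sigma-2}$. Here and below $C$ does not depend on $\varepsilon$. Using also \eqref{arg} we get
\begin{equation}\label{always}
|\Psi'(s)|\le Cs^{2\sigma-2}\qquad\hbox{for almost every }s\in(0,1).
\end{equation}

Let $G$ be the subset of $Y$ where $\chi=1$, $\zeta'=1$ and $\ell|\xi|\le1$. On $G$ we have $\mathfrak p/|b|^2\ge\rho|\xi|^2/(16M)$. On the rest of $Y$ we use $\mathfrak p\ge0$, $\zeta'\ge-\varepsilon$ and $\int\mathfrak p\le Cs^{2\sigma-2}$. By \eqref{rot},
\begin{equation}\label{drift}
-\Psi'\ge\frac1{16M}\int_G\rho|\xi|^2-\big(C\varepsilon+o(1)\big)s^{2\sigma-2}.
\end{equation}

\smallskip
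\emph{Lower bound on $G$.}
For fixed $\varepsilon$ we have $\int_{Y\setminus G}\rho=o(1)$. Indeed $b\to b_0$ in measure on $Y$, $\rho\to\nu$ in $L^1$, and $\int_{Y\cap\{\ell|\xi|>1\}}\rho\le Cs^\sigma$ by \eqref{xi}. Since $m=\rho\xi+\Im(\bar v(\nabla v-i\xi v))$,
$$\Big|\int m\cdot\varphi\Big|\le\|f\|\Big(\int_G\rho|\xi|^2\Big)^{1/2}+\|f\|\,\|\nabla v-i\xi v\|+\|\nabla v\|\Big(\int_{\R^n\setminus G}\rho\Big)^{1/2}.$$
By \eqref{c1}, \eqref{xi} and the choice of $M$, it follows that
$$\int_G\rho|\xi|^2\ge c_1^2\|f\|^{-2}s^{2\sigma-2}$$
when $s+\delta(s)$ is small.

\smallskip
\emph{Conclusion.}
We fix $\varepsilon$ small enough in \eqref{drift}. Then there are $c_2,\delta_0>0$ such that $-\Psi'(s)\ge c_2s^{2\sigma-2}$ for almost every $s$ with $s+\delta(s)\le\delta_0$. By \eqref{dissip}, the times in $[\tau,2\tau]$ that violate this condition form a proportion that tends to zero as $\tau\to0$. At those times we use \eqref{always}. We obtain, for small $\tau$,
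$$\Psi(\tau)-\Psi(2\tau)\ge c\,\tau^{2\sigma-1}.$$
The right hand side tends to infinity because $\sigma<1/2$, whereas $\Psi$ is bounded. This contradiction shows that $f=0$.
\end{proof}

\end{document}
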